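# Local nondeterminism, small deviations and persistence for Hermite processes of every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z$ be the Hermite process of any order $q\ge1$ and index $H\in(1/2,1)$. We bound the joint characteristic function of its increments by a product of one-variable factors, uniformly in the number and position of the increments. We then prove that the small-ball constant
$$\kappa=-\lim_{\varepsilon\to0}\varepsilon^{1/H}\log\mathbb P\Big(\sup_{[0,1]}|Z|\le\varepsilon\Big)$$
exists in $(0,\infty)$. We deduce Chung's law of the iterated logarithm and the exact modulus of non-differentiability, both with constant $\kappa^H$. We also obtain jointly continuous local times with sharp moduli in time, and entire, strictly positive finite-dimensional densities. Finally, we prove that the persistence exponent is $1-H$ at every order.

## 1. Introduction

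Fix $q\ge1$ and $H\in(1/2,1)$. Put
$$\alpha=\frac{2(1-H)}q,\qquad \beta=\frac{1+\alpha}2,\qquad k_s(x)=B(1-\beta,\alpha)^{-1/2}(s-x)_+^{-\beta},$$
so that $\int k_sk_t=|s-t|^{-\alpha}$. Let $W$ be an isonormal process on $\mathfrak H=L^2(\mathbb R)$, with multiple integrals $I_q$. A *weight* is a bounded real Borel function of compact support. For a weight $w$ set
$$f_w=\int w(s)k_s^{\otimes q}\,ds,\qquad Z(w)=aI_q(f_w),\qquad a=\sqrt{H(2H-1)/q!}.$$

The Hermite process [DM, T] is the continuous process $(Z_t)_{t\in\mathbb R}$ with $Z_0=0$ and $Z_t-Z_s=Z(\mathbf 1_{[s,t]})$ for $s<t$. It is $H$-self-similar, has stationary increments, and $\mathbb EZ_1^2=1$. The case $q=1$ is fractional Brownian motion, and $q=2$ is the Rosenblatt process. For a compact interval $J$ write
$$Z(J)=Z(\mathbf 1_J),\qquad R(J)=\sup_{s,t\in J}|Z_t-Z_s|,\qquad S_t=\sup_{0\le s\le t}|Z_s|.$$

### Previous results

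For $q=1$ the fine theory is classical. See [Be, X] for local nondeterminism and local times, [MR, LL] for small balls and Chung's law, and [Mol] for persistence. For $q\ge2$ the best results known to me are the following.

* **Densities.** Loosveldt, Nachit, Nourdin and Tudor proved absolute continuity of the finite-dimensional laws for all $q$ [L1], and smoothness for $q=2$ [L2]. Moldavskaya proved smoothness for $q=3$ [M1] and then for all $q$ [M2]. Bounds uniform over time grids of fixed size are in [L2, M1] for $q\le3$. The all-order result [M2] is explicitly not uniform in the grid.
* **Local times and oscillations.** For $q=2$, Kerchev, Nourdin, Saksman and Viitasaari [KNSV] proved joint continuity of local times by spectral methods. Their one-sided moduli were sharpened in [SSV, HTV]. The Fourier bounds of those papers also imply a small-ball upper bound for $q=2$. For general $q$, Ayache [A] proved a quasi-optimal lower bound on local oscillations.
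* **Persistence.** Aurzada and Mönch [AM] found the exponent $1-H$ for $q=2$. For $q\ge3$ they obtained bounds with the conjectured exponent, but with non-matching barriers.

### New results

Put $\Psi(x)=\min\{x^2,|x|^{1/H}\}$. Intervals are *non-overlapping* if their interiors are disjoint.

**Theorem A (local nondeterminism).** There is $c=c(q,H)>0$ with the following property. Let $J_1,\dots,J_n$ be non-overlapping compact intervals of positive length. Let $\mathcal G$ be generated by the increments of $Z$ over all intervals that overlap none of them. For every $\xi\in\mathbb R^n$, almost surely,
$$\Big|\mathbb E\Big[\exp\Big(i\sum_j\xi_jZ(J_j)\Big)\,\Big|\,\mathcal G\Big]\Big|\le\prod_{j=1}^n\exp\big(-c\,\Psi(\xi_j|J_j|^H)\big).$$

**Corollary A′ (densities).** The density $p$ of $(|J_j|^{-H}Z(J_j))_{j\le n}$ is strictly positive and extends to an entire function on $\mathbb C^n$. With constants independent of the intervals,
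$$|p(x+iy)|\le C^n\exp\Big(C\sum_j|y_j|^{1/(1-H)}\Big),\qquad |\partial^\nu p(x)|\le C_{n,\nu}e^{-c_{n,\nu}|x|^{2/q}}.$$
Here $C$ depends only on $q$ and $H$.

**Theorem B (the small-ball constant).** There is $\kappa=\kappa(q,H)\in(0,\infty)$ such that
$$\lim_{\varepsilon\to0}\varepsilon^{1/H}\log\mathbb P(S_1\le\varepsilon)=\lim_{\varepsilon\to0}\varepsilon^{1/H}\log\mathbb P(R[0,1]\le2\varepsilon)=-\kappa .$$

**Theorem C (exact lower path laws).** Almost surely,
$$\liminf_{t\to0^+}\frac{S_t}{(t/\log|\log t|)^H}=\liminf_{t\to\infty}\frac{S_t}{(t/\log\log t)^H}=\kappa^H,$$
and
$$\lim_{r\to0}\ \inf_{0\le t\le1}\ \sup_{0\le s\le r}\frac{|Z_{t+s}-Z_t|}{(r/\log(1/r))^H}=\kappa^H .$$

**Theorem D (local times).** The process $Z$ has a local time $\mathcal L(x,[0,t])$ that is jointly continuous in $(x,t)$ and locally Hölder in $x$ of every order below $(1-H)/(2H)$. Put $\mathcal L^*(J)=\sup_x\mathcal L(x,J)$. There are constants $0<c<C<\infty$ such that, for large $u$,
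$$e^{-Cu^{1/H}}\le\mathbb P(\mathcal L^*[0,1]\ge u)\le e^{-cu^{1/H}}.$$
Almost surely,
$$c\le\limsup_{r\to0}\frac{\mathcal L^*[0,r]}{r^{1-H}(\log\log\frac1r)^H}\le C,\qquad\text{and}\qquad c\le\sup_{0\le t\le1}\frac{\mathcal L^*[t,t+r]}{r^{1-H}(\log\frac1r)^H}\le C\quad\text{for all small }r.$$

**Theorem E (persistence).** As $T\to\infty$,
$$\mathbb P\Big(\sup_{[0,T]}Z\le1\Big)=T^{-(1-H)+o(1)}.$$

To my knowledge, Theorems B and C are new for every $q\ge2$, and Theorems A, D and E are new for every $q\ge3$. We give no formula for $\kappa$; none is known even for $q=1$.

**Method.** The proofs use three main ideas.

1. The Hermite kernel is exactly diagonal on an explicit Bessel family of vectors. Weyl differencing then gives Theorem A.
2. A feedback argument in a finite-range model keeps $Z$ in a strip at an exponential cost.
3. Up to an arbitrarily small error, separated time blocks interact through finitely many Gaussian modes per block. Optimizing over these modes does not change the small-ball rate. This replaces the convexity arguments of the Gaussian case, which are unavailable for $q\ge2$.

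## 2. Preliminaries

Constants $c,C\in(0,\infty)$ may change from line to line. They depend on $q,H$ and on parameters held fixed in the argument.

For a weight $u$ and $h\in\mathfrak H$, put $Ku=\int u(s)k_s\,ds$ and $K^*h(s)=\int k_sh$. The theorems of Tonelli and Fubini give
$$\begin{gathered}\langle Ku,Kv\rangle=\iint u(s)v(t)|s-t|^{-\alpha}ds\,dt,\qquad \langle Ku,h\rangle=\int u\,K^*h,\\ \langle f_w,h_1\otimes\dots\otimes h_q\rangle=\int w\prod_{l=1}^q K^*h_l .\end{gathered}\tag{2.1}$$

For an interval $J$, let $\mathfrak H_J$ be the closure of the set of $Ku$ with $u$ a weight supported in $J$. For a closed subspace $\mathfrak K$, let $\sigma(\mathfrak K)$ be the completed $\sigma$-field generated by $W(h)$, $h\in\mathfrak K$. Let $\rho(\mathfrak K,\mathfrak K')$ be the supremum of $\langle h,h'\rangle$ over unit vectors $h\in\mathfrak K$, $h'\in\mathfrak K'$.

### Standard tools

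**(T1) Hypercontractivity** [N]. If $X$ lies in the sum of the chaoses of order at most $q$, then $\|X\|_p\le(p-1)^{q/2}\|X\|_2$ for $p\ge2$. Dyadic chaining gives $\|R[0,1]\|_p\le Cp^{q/2}$, and hence
$$\mathbb P(R(J)>x|J|^H)\le Ce^{-cx^{2/q}}.\tag{2.2}$$
If $X$ is also centered, then $\mathbb EX_+=\mathbb EX_-=\frac12\mathbb E|X|\ge c\|X\|_2$. By the Paley–Zygmund inequality there is $\vartheta=\vartheta(q)>0$ such that, for either sign,
$$\mathbb P(\pm X\ge\vartheta\|X\|_2)\ge\vartheta.\tag{2.3}$$

**(T2) Gaussian Hölder inequality** [CDP]. Suppose that $\|\sum h_j\|^2\le p\sum\|h_j\|^2$ whenever $h_j\in\mathfrak K_j$. Then
$$\mathbb P\Big(\bigcap_j A_j\Big)\le\prod_j\mathbb P(A_j)^{1/p}\qquad\text{for }A_j\in\sigma(\mathfrak K_j).$$
The finite-dimensional statement in [CDP] extends to closed subspaces by martingale convergence. By Schur's test one may take $p=1+\sup_i\sum_{j\ne i}\rho(\mathfrak K_i,\mathfrak K_j)$.

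**(T3) Isoperimetry and shifts** [Le]. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^{\mathbb N}$, and let $\mathbb B$ be the closed unit ball of $\ell^2$. If $\gamma(A)\ge\delta>0$, then
$$\gamma(A+(r+C_\delta)\mathbb B)\ge1-e^{-r^2/2}\qquad(r\ge0),$$
with $C_{1/2}=0$. For $h\in\ell^2$, the Cameron–Martin formula gives $\gamma(A+h)\ge e^{-\|h\|^2/2}\gamma(A)$ when $A$ is symmetric. Together with Hölder's inequality it gives, for every Borel set $A$,
$$\sqrt{-2\log\gamma(A+h)}\le\sqrt{-2\log\gamma(A)}+\|h\|.\tag{2.4}$$

**(T4) Gaussian correlation inequality** [R]. Closed symmetric convex sets are positively correlated under every centered Gaussian measure.

### Three lemmas on the kernel

**Lemma 1.**

(i) The law of $Z$ is unchanged if $(k_s)$ is replaced by any jointly measurable nonnegative family, on a $\sigma$-finite atomless measure space, that satisfies $\int k_sk_t=|s-t|^{-\alpha}$.

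(ii) If $w$ is supported in $J$, then $f_w\in\mathfrak H_J^{\otimes q}$. Thus the increments of $Z$ within $J$ are $\sigma(\mathfrak H_J)$-measurable.

*Proof.* Put $k_s^\delta=\delta^{-1}\int_s^{s+\delta}k_u\,du\in L^2$. Both $\int k_s^\delta k_t^\delta$ and $\int k_s^\delta k_t$ are at most $C|s-t|^{-\alpha}$, and both tend to $|s-t|^{-\alpha}$ as $\delta\to0$. Since $q\alpha<1$, dominated convergence gives
$$\int w(s)(k_s^\delta)^{\otimes q}ds\longrightarrow f_w\quad\text{in }L^2.$$
Now $I_q((k_s^\delta)^{\otimes q})$ is a Hermite polynomial in $W(k_s^\delta)$, and the law of the process $s\mapsto W(k^\delta_s)$ is determined by its covariance. This proves (i).

If the support of $w$ lies in the interior of $J$, the approximants belong to $\mathfrak H_J^{\otimes q}$ for small $\delta$. Truncating $w$ near the endpoints gives (ii). ∎

**Lemma 2 (dual vectors).** For each compact interval $J$ of positive length there is a unit vector $e_J\in\mathfrak H$ such that
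$$K^*e_J=c_0|J|^{-\alpha/2}\mathbf 1_J\quad\text{a.e.},$$
where $c_0>0$ depends only on $\alpha$. For non-overlapping intervals $J_j$,
$$\Big\|\sum_jx_je_{J_j}\Big\|^2\le2\sum_jx_j^2.\tag{2.5}$$

*Proof.* Put
$$g_{[s,t]}(x)=c_1\big((x-s)_+^{\beta-1}-(x-t)_+^{\beta-1}\big).$$
This is the reflected Mandelbrot–Van Ness kernel of index $\alpha/2$. It is square integrable because $-1/2<\beta-1<0$. By scaling, we can choose $c_1>0$ so that $\|g_J\|^2=|J|^\alpha$.

For $u>s$ we have $\int_s^u(u-x)^{-\beta}(x-s)^{\beta-1}dx=B(\beta,1-\beta)$. Hence $K^*g_J=c_0\mathbf 1_J$ a.e. Set $e_J=|J|^{-\alpha/2}g_J$.

The map $J\mapsto g_J$ is additive, so polarization gives
$$2\langle g_{[s,t]},g_{[u,v]}\rangle=|v-s|^\alpha-|v-t|^\alpha+|u-t|^\alpha-|u-s|^\alpha.$$
This is nonpositive for non-overlapping intervals, by concavity of $x^\alpha$. It is nonnegative if $[s,t]\subset[u,v]$, by monotonicity.

By adding intervals with zero coefficients, we may assume that the $J_j$ partition an interval. The matrix $G_{ij}=\langle g_{J_i},g_{J_j}\rangle$ then has nonpositive off-diagonal entries and nonnegative row sums. Therefore $\sum_j|G_{ij}|\le2G_{ii}$, and $\sum_{i,j}y_iy_jG_{ij}\le2\sum_iy_i^2G_{ii}$. This is (2.5). ∎

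By (2.1) and Lemma 2, every weight $u$ satisfies
$$\langle Ku,e_J\rangle=c_0|J|^{-\alpha/2}\int_Ju,\qquad\text{hence}\qquad\Big|\int_Ju\Big|\le C|J|^{\alpha/2}\|Ku\|.\tag{2.6}$$

**Lemma 3 (angles).**

(i) If $d\ge2r$, then $\rho(\mathfrak H_{[0,r]},\mathfrak H_{[d,\infty)})\le C(r/d)^{\alpha/2}$. The same holds after translating or reflecting both intervals.

(ii) For each $\eta>0$ there is a finite-dimensional $E\subset\mathfrak H_{[0,1]}$ with the following property. If $\mathfrak K_j$ is the translate of $\mathfrak H_{[0,1]}\ominus E$ by $j(1+\eta)$, $j\in\mathbb Z$, then $\sum_{j\ne0}\rho(\mathfrak K_0,\mathfrak K_j)\le\eta$.

(iii) For $h\in\mathfrak H_{(-\infty,0]}$ and $h'\in\mathfrak H_{[0,\infty)}$ we have $\|h\|\le C\|h+h'\|$.

*Proof.* In (i) and (ii), take weights $u,v$ on the two relevant intervals with $\|Ku\|=\|Kv\|=1$. Let $U,V$ be their primitives vanishing at $-\infty$.

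(i) By (2.6), $|U|\le Cr^{\alpha/2}$, and $|V(t)|\le Ct^{\alpha/2}$ for $t\ge d$. For $t\ge d$ put $\phi(t)=\int u(s)(t-s)^{-\alpha}ds$. Integration by parts in $s$ gives $|\phi'(t)|\le Cr^{\alpha/2}t^{-\alpha-1}$. Hence
$$|\langle Ku,Kv\rangle|=\Big|\int_d^\infty V\phi'\Big|\le C(r/d)^{\alpha/2}.$$
The first bilinear form in (2.1) is invariant under translations and reflections.

(ii) Let $E$ be spanned by the projections onto $\mathfrak H_{[0,1]}$ of the vectors $e_{[(i-1)/m,i/m]}$, $1\le i\le m$. A dense linear subspace meets a closed subspace of finite codimension in a dense subset. So it suffices to consider $Ku\in\mathfrak K_0$ and $Kv\in\mathfrak K_j$.

By (2.6), $u$ has integral zero over each of the $m$ cells. Thus $U$ is supported in $[0,1]$ and $|U|\le Cm^{-\alpha/2}$. The same holds for $V$ on the translated interval, which is at distance at least $\eta|j|$. Therefore
$$|\langle Ku,Kv\rangle|=\Big|\iint U(s)V(t)\,\partial_s\partial_t|s-t|^{-\alpha}ds\,dt\Big|\le Cm^{-\alpha}(\eta|j|)^{-\alpha-2}.$$
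Sum over $j\neq0$ and take $m$ large.

(iii) We have $\|Ku\|^2=c\int|\hat u(\xi)|^2|\xi|^{\alpha-1}d\xi$. The Hilbert transform is bounded on $L^2(|\xi|^{\alpha-1}d\xi)$, by the classical Hardy–Littlewood theorem for power weights with exponent in $(-1,1)$. Hence $\|K(u\mathbf 1_{(-\infty,0)})\|\le C\|Ku\|$, and (iii) follows by density. ∎

## 3. Local nondeterminism

The differencing step below is Weyl's method. Its use for characteristic functions of polynomials in independent variables goes back to Götze [G]. Restricting a tensor to a diagonal subtensor is also a familiar device for analytic rank [Lo].

**Proposition 4.** With $J_j$ and $\mathcal G$ as in Theorem A, every weight $w$ satisfies
$$\big|\mathbb E[e^{iZ(w)}\mid\mathcal G]\big|\le\exp\Big(-c\sum_j\min\{1,\lambda_j^2\}\Big),\qquad\lambda_j=|J_j|^{H-1}\int_{J_j}w,$$
where $c=c(q,H)>0$.

*Proof.* Write $e_j=e_{J_j}$ and $E=\operatorname{span}(e_1,\dots,e_n)$. By (2.6) and Lemma 1(ii), $\mathcal G\subset\sigma(E^\perp)$. It therefore suffices to condition on $\sigma(E^\perp)$.

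Let $X$ be the standard Gaussian vector in $E$ defined by $\langle X,e\rangle=W(e)$ for $e\in E$. It is independent of $\sigma(E^\perp)$. Conditionally, $Z(w)=P(X)$, where $P$ is a polynomial of degree at most $q$. Its homogeneous part of degree $q$ is the deterministic form $x\mapsto a\langle f_w,x^{\otimes q}\rangle$.

Let $N_{lj}$ be independent standard normal variables, and put
$$Y_l=(2q)^{-1/2}\sum_jN_{lj}e_j,\qquad1\le l\le q.$$
By (2.5) and duality, $\sum_je_j\otimes e_j\le2\,\mathrm{Id}_E$. Hence $X$ has the law of $Y_0+Y_1+\dots+Y_q$ for a suitable independent centered Gaussian vector $Y_0$ in $E$.

Fix $Y_0=y$, and let $Y_l^0,Y_l^1$ be independent copies of $Y_l$. Applying the Cauchy–Schwarz inequality once in each of $Y_1,\dots,Y_q$ gives
$$\big|\mathbb Ee^{iP(y+Y_1+\dots+Y_q)}\big|^{2^q}\le\mathbb E\exp\Big(i\sum_{\epsilon\in\{0,1\}^q}(-1)^{|\epsilon|}P\Big(y+\sum_lY_l^{\epsilon_l}\Big)\Big).$$
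The alternating sum is a $q$-fold difference. It annihilates all terms of degree below $q$ and equals
$$q!\,a\,\Big\langle f_w,\bigotimes_{l=1}^q(Y_l^0-Y_l^1)\Big\rangle .$$

By (2.1) and Lemma 2, $\langle f_w,e_{j_1}\otimes\dots\otimes e_{j_q}\rangle$ vanishes unless all the indices are equal. If they all equal $j$, its value is $c_0^q\lambda_j$, because $q\alpha/2=1-H$. The alternating sum therefore has the law of $c_2\sum_j\lambda_j\prod_lN_{lj}$, where $c_2=q!\,a\,c_0^qq^{-q/2}$.

These summands are independent. Integrating out one normal variable gives
$$0<\mathbb Ee^{i\lambda N_1\cdots N_q}=\mathbb Ee^{-\lambda^2N_1^2\cdots N_{q-1}^2/2}\le1-c(1-e^{-\lambda^2/2})\le e^{-c'\min\{1,\lambda^2\}}.$$
Multiply over $j$, take the $2^q$-th root, and average over $y$. ∎

**Proof of Theorem A.** Take $w=\sum_j\xi_j\mathbf 1_{J_j}$ and put $x_j=|\xi_j||J_j|^H$. If $x_j\le1$, keep $J_j$; it contributes $x_j^2$ to the sum in Proposition 4. If $x_j>1$, split $J_j$ into $\lfloor x_j^{1/H}\rfloor\ge x_j^{1/H}/2$ equal pieces; each piece contributes $1$. Apply Proposition 4 to the resulting family of intervals. ∎

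**Proof of Corollary A′.** The characteristic function is bounded by $\prod_je^{-c\Psi(\xi_j)}$. By Young's inequality,
$$\int_{\mathbb R} e^{|\xi y|-c\Psi(\xi)}d\xi\le Ce^{C|y|^{1/(1-H)}}.$$
Fourier inversion gives the entire extension and its bound. It also bounds each derivative of $p$ on $\mathbb R^n$, uniformly in the intervals.

On the unit ball $B$ centered at $x$, the Gagliardo–Nirenberg inequality gives
$$|\partial^\nu p(x)|\le C_{n,\nu}\|p\|_{L^1(B)}^\theta\|p\|_{C^{|\nu|+1}(B)}^{1-\theta},\qquad\theta=\frac1{n+|\nu|+1}.$$
Together with (2.2), this proves the tail estimate.

For positivity we use the result of [M2] that the Malliavin determinant of a vector of non-overlapping increments has all negative moments. Malliavin integration by parts [N, §2.1] then gives $\int_{\{p>0\}}|\nabla p|^kp^{1-k}<\infty$ for every $k$. Apply Morrey's inequality to $(p+\delta)^{1/k}$ with $k>n$, and let $\delta\to0$. This shows that $p^{1/k}$ is Hölder of order $1-n/k$. At a zero $x_0$ of $p$ we would thus have $p(x)=O(|x-x_0|^{k-n})$ for every $k$. This is impossible for a nonzero analytic function. ∎

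## 4. The order of the small-ball probability

**Proposition 5.** For all small $\varepsilon>0$,
$$e^{-C\varepsilon^{-1/H}}\le\mathbb P(S_1\le\varepsilon)\le\mathbb P(R[0,1]\le2\varepsilon)\le e^{-c\varepsilon^{-1/H}}.$$

*Proof.* The joint density of $n$ consecutive unit increments is at most $C^n$. Hence $\mathbb P(R[0,n]\le\varepsilon_0)\le e^{-n}$ for a fixed small $\varepsilon_0$. Scaling gives the upper bound.

For the lower bound it suffices, again by scaling, to find constants $M,A,C$ such that
$$\mathbb P(S_{nM}\le2A)\ge e^{-Cn}\qquad\text{for all }n\ge1.\tag{4.1}$$

*Step 1: a finite-range model.* We use a cone construction of the kind familiar from multiplicative cascades. Equip $\mathbb R\times(0,\infty)$ with the measure $\alpha(\alpha+1)\ell^{-\alpha-2}dx\,d\ell$, and put $\tilde k_s(x,\ell)=\mathbf 1\{s-\ell\le x\le s\}$. Then
$$\int\tilde k_s\tilde k_t=\alpha(\alpha+1)\int_0^\infty(\ell-|s-t|)_+\,\ell^{-\alpha-2}d\ell=|s-t|^{-\alpha}.$$
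By Lemma 1(i), we may build $Z$ from these kernels.

Write $\tilde k_s=k_s^0+k_s^1$, according to whether $\ell\le1$ (*fine noise*) or $\ell>1$ (*coarse noise*). The process $V_s=W(k_s^1)$ is stationary and Gaussian. Its covariance is $1+\alpha-\alpha|s-t|$ for $|s-t|\le1$, so it has a continuous version. The kernel $k_s^0$ is supported in $x\in[s-1,s]$. The function $r_0(s-t)=\int k_s^0k_t^0$ satisfies $0\le r_0(t)\le|t|^{-\alpha}$, and $r_0\ge c$ on $[-\frac12,\frac12]$.

Let $P_m$ be the monic Hermite polynomial of degree $m$ for variance $1+\alpha$. Splitting each variable of the multiple integral into its fine and coarse parts gives
$$Z(J)=a\int_JP_q(V_u)\,du+Y(J),\qquad Y(J)=a\sum_{m=1}^q\binom qmI_m\Big(\int_JP_{q-m}(V_u)(k_u^0)^{\otimes m}du\Big).\tag{4.2}$$
The integrals in $Y$ are taken with respect to the fine noise, with $V$ frozen.

*Step 2: confining the coarse noise.* Let $x_0$ be a real zero of $P_q$. For an integer $M\ge4$ to be chosen, put
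$$\mathcal V=\Big\{\sup_{[0,nM]}|V-x_0|\le1/M\Big\}.$$
Shifting the noise by a fixed multiple of $\mathbf 1_{[-2,nM]\times[1,2]}$ adds $x_0$ to $V$ throughout $[0,nM]$. This shift has squared norm at most $CnM$. By (T3) and (T4),
$$\mathbb P(\mathcal V)\ge e^{-CnM}\,\mathbb P\Big(\sup_{[0,1]}|V|\le1/M\Big)^{nM}\ge e^{-C_Mn}.\tag{4.3}$$
Here we used that a centered Gaussian measure on $C[0,1]$ charges every ball about zero.

Now condition on the coarse noise, on the event $\mathcal V$, and write $\mathbb P',\mathbb E'$ for the conditional law. The functions $P_m(V_u)$ are bounded by $C$ on $[0,nM]$. By (4.2), for $J\subset[0,nM]$ with $|J|\le1$,
$$\mathbb E'Z(J)^2+\mathbb E'Y(J)^2\le C|J|^{2H}.\tag{4.4}$$

*Step 3: blocks and separators.* For $1\le j\le n$ put $J_j=[(j-1)M,jM]$, $D_j=Z(J_j)$ and $R_j=R(J_j)$. Let $\sigma_j$ be the fine noise over $x\in[jM-1,jM]$, and let $\iota_j$ be the fine noise over $x\in[(j-1)M,jM-1]$. Write $\sigma=(\sigma_0,\dots,\sigma_n)$.

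The pair $(D_j,R_j)$ depends only on $(\sigma_{j-1},\iota_j,\sigma_j)$. Hence these pairs are independent given $\sigma$. Let $J_j'$ be $J_j$ with a unit interval removed at each end. Then $Y(J_j')$ depends only on $\iota_j$.

We claim that, with constants $c_*,C_*$ independent of $M$ and $n$,
$$\operatorname{Var}'(D_j\mid\sigma)\ge c_*M,\qquad\mathbb E'\big|\mathbb E'[D_j\mid\sigma]\big|\le C_*,\qquad\mathbb E'R_j\le C_*M.\tag{4.5}$$

For the first bound, consider the component of $D_j$ in the $q$-th chaos of $\iota_j$. Its kernel is deterministic and dominates $a\int_{J_j'}(k_u^0)^{\otimes q}du$ pointwise. Its variance is therefore at least $a^2q!\iint_{J_j'\times J_j'}r_0(s-t)^qds\,dt\ge c_*M$.

For the second bound, the drift in (4.2) is at most $C$, because $|P_q(V_u)|\le C/M$. The term $Y(J_j')$ is centered and independent of $\sigma$. The two remaining unit intervals are controlled by (4.4).

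The third bound follows from (4.4) by dyadic chaining on each unit interval, since $2H>1$.

Define
$$G_j=\big\{|\mathbb E'[D_j\mid\sigma]|\le16C_*,\quad \mathbb E'[R_j\mid\sigma]\le16C_*M\big\}.$$
This event depends only on $(\sigma_{j-1},\sigma_j)$, and $\mathbb P'(G_j^c)\le1/8$. So $\pi_j=\mathbb P'(G_1\cap\dots\cap G_j)$ satisfies $\pi_0=1$, $\pi_1\ge7/8$ and $\pi_j\ge\pi_{j-1}-\pi_{j-2}/8$. Induction gives $\pi_j\ge\pi_{j-1}/2$, and hence $\pi_n\ge2^{-n}$.

*Step 4: feedback.* Fix $M$ with $\vartheta\sqrt{c_*M}>16C_*$, and put $A=32C_*M/\vartheta$. On $G_j$, the bounds (2.3) and (4.5) and Markov's inequality give, for either sign,
$$\mathbb P'(\pm D_j\ge0,\ R_j\le A\mid\sigma)\ge\vartheta/2.$$
Reveal the blocks in order. On $\bigcap_jG_j$, with conditional probability at least $(\vartheta/2)^n$, we have $D_jZ_{(j-1)M}\le0$ and $R_j\le A$ for every $j$. In that case $|Z_{jM}|\le A$ for all $j$, by induction, and so $S_{nM}\le2A$. Combining this with $\pi_n\ge2^{-n}$ and (4.3) proves (4.1). ∎

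## 5. Existence of the small-ball constant

The main step is to show that finitely many Gaussian coordinates have no effect on the small-ball rate. The proof adapts the isoperimetric method of Borell and Ledoux for large deviations of Wiener chaos [Le].

**Proposition 6.** Let $E\subset\mathfrak H_{[0,1]}$ be finite-dimensional and let $0<\eta<1$. For all small $\varepsilon$ there is an event $B_\varepsilon\in\sigma(\mathfrak H_{[0,1]}\ominus E)$ that contains $\{R[0,1]\le\varepsilon\}$ up to a null set and satisfies
$$\mathbb P(B_\varepsilon)\le\mathbb P\big(R[0,1]\le(1+\eta)\varepsilon\big)^{1-\eta}.$$

*Proof.* Write $R=R[0,1]$ and $f_t=f_{\mathbf 1_{[0,t]}}$. We may assume $d=\dim E\ge1$. Choose an orthonormal basis of $\mathfrak H_{[0,1]}$ whose first $d$ vectors span $E$. This identifies $\mathfrak H_{[0,1]}$ with $\ell^2$. By Lemma 1(ii), $Z|_{[0,1]}$ is a function of the corresponding Gaussian coordinates $\omega=(x,\zeta)\in\mathbb R^d\times\mathbb R^{\mathbb N}$.

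*Step 1: a version defined along all shifts.* For $0\le j\le q$, the Malliavin derivatives satisfy $\mathbb E\|D^j(Z_t-Z_s)\|^2=C_j|t-s|^{2H}$. By Kolmogorov's criterion, $D^jZ$ is an integrable random element of $C([0,1];(\ell^2)^{\otimes j})$.

Let $\Pi_N$ be the projection onto the first $N$ coordinates, and put $Z^N_t=aI_q(\Pi_N^{\otimes q}f_t)$. This is a polynomial in $\omega_1,\dots,\omega_N$, and
$$D^jZ^N=\Pi_N^{\otimes j}\,\mathbb E[D^jZ\mid\omega_1,\dots,\omega_N].$$
By Banach-valued martingale convergence, and because $\Pi_N^{\otimes j}\to\mathrm{Id}$ uniformly on compact sets, $D^jZ^N\to D^jZ$ uniformly on $[0,1]$ almost surely.

Let $\Omega_0$ be the set where all $q+1$ sequences converge uniformly, and use the limits as versions. Taylor's formula for the polynomials $D^jZ^N$ shows that $\Omega_0+\ell^2=\Omega_0$. It also shows that, for all $\omega\in\Omega_0$ and $h\in\ell^2$,
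$$Z_t(\omega+h)=Q_t(h)+\sum_{j<q}\frac1{j!}\langle D^jZ_t(\omega),h^{\otimes j}\rangle,\tag{5.1}$$
where
$$Q_t(h)=a\langle f_t,h^{\otimes q}\rangle=a\int_0^t(K^*h)^q.$$
In particular $\Omega_0=\mathbb R^d\times\Omega_0'$ for a set $\Omega_0'$ of full measure. Define
$$B_\varepsilon=\Big\{\zeta\in\Omega_0':\inf_{x\in\mathbb R^d}R(x,\zeta)\le\varepsilon\Big\}.$$
This set is measurable, since $R$ is continuous in $x$. It has the required inclusion property.

*Step 2: coercivity.* For $0<\theta<1$ we claim that
$$m_\theta:=\inf\{\|Q(h)\|_\infty:\ h\in\mathfrak H_{[0,1]},\ \|h\|\le1,\ \|\Pi_dh\|\ge\theta/2\}>0.$$
The constraint set is weakly sequentially compact, because $\Pi_d$ has finite rank. Each $Q_t$ is weakly sequentially continuous. So if $m_\theta=0$, there is a nonzero $h\in\mathfrak H_{[0,1]}$ with $Q_t(h)=0$ for all $t\in[0,1]$. Then $K^*h=0$ a.e. on $[0,1]$. By (2.1), $h$ is orthogonal to $\mathfrak H_{[0,1]}$, which is a contradiction.

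*Step 3: only small values of $x$ matter.* Put $\pi=\mathbb P(R\le(1+\eta)\varepsilon)$, and define $r$ by $\pi=e^{-r^2/2}$. By Proposition 5, $r$ is finite and $r^2\ge c\varepsilon^{-1/H}$. In particular, for small $\varepsilon$ the number $r$ is large and $\varepsilon\ge cr^{-2}$.

Choose $C_1$ so that
$$\mathcal A=\Big\{\zeta\in\Omega_0':\sum_{j<q}\sup_t\|D^jZ_t(0,\zeta)\|\le C_1\Big\}$$
has probability at least $1/2$. By (T3), $\mathcal A+r\mathbb B$ has probability at least $1-\pi$.

Let $\zeta=\zeta_0+g$ with $\zeta_0\in\mathcal A$ and $\|g\|\le r$, and put $h=(x,g)$. By (5.1) at $\omega=(0,\zeta_0)$,
$$\|Z(x,\zeta)-Q(h)\|_\infty\le C_1(1+\|h\|)^{q-1}.$$
Take $\theta=\sqrt\eta/2$. If $|x|\ge\theta r$, then $\theta r\le\|h\|\le2|x|/\theta$. By homogeneity of $Q$,
$$R(x,\zeta)\ge\|Z(x,\zeta)\|_\infty\ge m_\theta\|h\|^q-C_1(1+\|h\|)^{q-1}>1$$
once $r$ is large enough.

*Step 4: comparison.* Let $\zeta\in B_\varepsilon\cap(\mathcal A+r\mathbb B)$. There is an $x$ with $R(x,\zeta)\le(1+\eta/2)\varepsilon$, and Step 3 forces $|x|\le\theta r$.

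By (5.1), $R(\cdot,\zeta)$ is $Cr^{q-1}$-Lipschitz on the unit ball about $x$. Since $\varepsilon\ge cr^{-2}$, for small $\varepsilon$ we have $R(x',\zeta)\le(1+\eta)\varepsilon$ whenever $|x'-x|\le r^{-q-2}$. This ball has standard Gaussian measure at least
$$cr^{-d(q+2)}e^{-(\theta r+1)^2/2}\ge e^{-\theta^2r^2}=\pi^{\eta/2}$$
for large $r$. Fubini's theorem gives $\pi\ge\pi^{\eta/2}(\mathbb P(B_\varepsilon)-\pi)$. Hence $\mathbb P(B_\varepsilon)\le2\pi^{1-\eta/2}\le\pi^{1-\eta}$ for small $\varepsilon$. ∎

**Corollary 7 (decoupling).** Let $0<\eta<1/2$ and $J_j=j(1+\eta)+[0,1]$. There is $\varepsilon_\eta>0$ such that, for all $n$ and all $\varepsilon_0,\dots,\varepsilon_{n-1}\in(0,\varepsilon_\eta]$,
$$\mathbb P\big(R(J_j)\le\varepsilon_j\text{ for }0\le j<n\big)\le\prod_{j=0}^{n-1}\mathbb P\big(R[0,1]\le(1+\eta)\varepsilon_j\big)^{1-2\eta}.$$

*Proof.* Take $E$ and $\mathfrak K_j$ from Lemma 3(ii). Up to a null set, the event $\{R(J_j)\le\varepsilon_j\}$ is contained in the translate of $B_{\varepsilon_j}$, which belongs to $\sigma(\mathfrak K_j)$. Apply (T2) with $p=1+\eta$, then Proposition 6, and note that $(1-\eta)/(1+\eta)\ge1-2\eta$. ∎

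**Proof of Theorem B.**

*The range.* Put $\Lambda(\varepsilon)=-\varepsilon^{1/H}\log\mathbb P(R[0,1]\le\varepsilon)$ and $\lambda=\limsup_{\varepsilon\to0}\Lambda(\varepsilon)$. By Proposition 5, $0<\lambda<\infty$. Scaling gives
$$\mathbb P(R[0,T]\le\varepsilon)=\exp\big(-T\varepsilon^{-1/H}\Lambda(\varepsilon T^{-H})\big).$$
Fix $\varepsilon\le\varepsilon_\eta$. Apply Corollary 7 to $\lfloor T/(1+\eta)\rfloor$ blocks in $[0,T]$, and let $T\to\infty$. This yields
$$\liminf_{\varepsilon'\to0}\Lambda(\varepsilon')\ge(1-2\eta)(1+\eta)^{-1-1/H}\Lambda((1+\eta)\varepsilon).$$
Take the limsup as $\varepsilon\to0$, and then let $\eta\to0$. We obtain $\Lambda(\varepsilon)\to\lambda$. This is the assertion for the range, with $\kappa=2^{-1/H}\lambda$.

*The supremum.* Since $R[0,1]\le2S_1$, only the lower bound on $\mathbb P(S_1\le\varepsilon)$ remains. Fix $0<\delta<1$.

Apply Corollary 7, rescaled to blocks of length $L$. Use the threshold $1$ for the blocks inside $[0,\delta T]$ and the threshold $2$ for the other blocks inside $[0,T]$. Let $T\to\infty$, then $L\to\infty$, then $\eta\to0$. This gives
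$$\limsup_{T\to\infty}\frac1T\log\mathbb P\big(R[0,\delta T]\le1,\ R[0,T]\le2\big)\le-\delta\lambda-(1-\delta)\kappa<-\kappa.$$
Therefore the event $F_T=\{R[0,T]\le2,\ R[0,\delta T]>1\}$ has probability $e^{-\kappa T+o(T)}$.

On $F_T$, the path visits the midpoint of its range over $[0,T]$ at some time $\tau\le\delta T$. Otherwise it would stay in one half of that range during $[0,\delta T]$. Hence $|Z_t-Z_\tau|\le1$ for all $t\in[0,T]$.

Cover $[0,T]$ by consecutive cells of length $T^{-2q}$. By (2.2), the probability that $Z$ has range above $\delta$ on some cell is at most $CT^{2q+1}e^{-c_\delta T^{4H}}=o(\mathbb P(F_T))$. On $F_T$, outside this exceptional event, some grid point $s\le\delta T$ satisfies $\sup_{t\in[s,T]}|Z_t-Z_s|\le1+\delta$.

A union bound over the polynomially many grid points, with stationarity of increments, gives
$$\mathbb P(S_{(1-\delta)T}\le1+\delta)\ge e^{-\kappa T+o(T)}.$$
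By scaling,
$$\liminf_{\varepsilon\to0}\varepsilon^{1/H}\log\mathbb P(S_1\le\varepsilon)\ge-\kappa\,\frac{(1+\delta)^{1/H}}{1-\delta}.$$
Let $\delta\to0$. ∎

## 6. Proof of Theorem C

For $x>0$ put $\nu=\kappa x^{-1/H}$. Thus $\nu>1$ if $x<\kappa^H$, and $\nu<1$ if $x>\kappa^H$.

**Chung's law.** Let $\phi(t)=(t/\log|\log t|)^H$. By Theorem B, as $t\to0$ or $t\to\infty$,
$$\mathbb P(S_t\le x\phi(t))=|\log t|^{-\nu+o(1)}.$$
If $x<\kappa^H$, these probabilities are summable along $t=(1+\delta)^{\pm k}$. Apply the Borel–Cantelli lemma, use monotonicity of $S_t$, and let $\delta\to0$. Both lower limits are therefore at least $\kappa^H$.

Now let $x>\kappa^H$, and choose $b>1$ with $b\nu<1$. Put $t_k=\exp(\pm k^b)$, with the sign matching the limit considered. Put $J_k=[t_k/k,t_k]$ and
$$A_k=\Big\{\sup_{t\in J_k}|Z_t-Z_{t_k/k}|\le x\phi(t_k)\Big\}\in\sigma(\mathfrak H_{J_k}).$$
Then $\mathbb P(A_k)\ge k^{-b\nu+o(1)}$, so $\sum_k\mathbb P(A_k)=\infty$.

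For large $k<l$, Lemma 3(i) and the inequality $l^b-k^b\ge l^{b-1}$ give
$$\rho(\mathfrak H_{J_k},\mathfrak H_{J_l})\le C\big(le^{-l^{b-1}}\big)^{\alpha/2}.$$
This is summable over all pairs, so (T2) applies with a finite $p$. For every large $k_0$,
$$\mathbb P\Big(\bigcap_{k\ge k_0}A_k^c\Big)\le\prod_{k\ge k_0}(1-\mathbb P(A_k))^{1/p}=0.$$
Thus infinitely many $A_k$ occur almost surely. By (2.2) and Borel–Cantelli, eventually $S_{t_k/k}\le t_k^Hk^{-H/2}=o(\phi(t_k))$. On $A_k$ we have $S_{t_k}\le S_{t_k/k}+x\phi(t_k)$. Both lower limits are therefore at most $x$.

**The modulus of non-differentiability.** Put
$$\psi(r)=\Big(\frac r{\log(1/r)}\Big)^H,\qquad m(r)=\inf_{0\le t\le1}\sup_{0\le s\le r}|Z_{t+s}-Z_t|,\qquad r_k=(1+\delta)^{-k}.$$
By Theorem B, both $\mathbb P(S_r\le x\psi(r))$ and $\mathbb P(R[0,r]\le2x\psi(r))$ equal $r^{\nu+o(1)}$.

Let $x<\kappa^H$. Consider the $O(1/r_k)$ intervals $[i\delta r_k,i\delta r_k+r_k]\subset[0,2]$ with $i$ an integer. By a union bound and Borel–Cantelli, for all large $k$ the range of $Z$ on each of them exceeds $2x\psi(r_k)$. Every interval $[t,t+r_{k-1}]$ with $t\in[0,1]$ contains one of them, so $m(r_{k-1})\ge x\psi(r_k)$. Since $m$ is monotone and $\delta$ is arbitrary, $\liminf m/\psi\ge\kappa^H$.

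Let $x>\kappa^H$, and choose $\nu<\nu'<1$. Put $n=\lfloor r^{-\nu'}\rfloor$ and
$$A_i=\Big\{\sup_{0\le s\le r}|Z_{i/n+s}-Z_{i/n}|\le x\psi(r)\Big\},\qquad0\le i<n.$$
These events have a common probability $\pi=r^{\nu+o(1)}$. By Lemma 3(i) and (T2), for $i\ne j$,
$$\mathbb P(A_i\cap A_j)\le\pi^{2/(1+\rho)}\le\pi^{2-2\rho},\qquad\rho=Cr^{(1-\nu')\alpha/2}.$$
Chebyshev's inequality for $\sum_i\mathbf 1_{A_i}$ gives
$$\mathbb P(m(r)>x\psi(r))\le\frac1{n\pi}+\pi^{-2\rho}-1=O(r^c).$$
Borel–Cantelli along $r_k$ and monotonicity of $m$ give $\limsup m/\psi\le\kappa^H$. ∎

## 7. Proof of Theorem D

Given Theorem A, the upper bounds follow the classical Fourier method [Be, GH, X, KNSV].

Fix $0\le\tau<(1-H)/(2H)$ and a compact interval $J\subset[0,\infty)$. We claim that
$$\int_{J^n}\int_{\mathbb R^n}\prod_j|u_j|^\tau\,\big|\mathbb Ee^{i\sum_ju_jZ_{t_j}}\big|\,du\,dt\le\big(C|J|^{1-H(1+\tau)}n^{H(1+\tau)}\big)^n.\tag{7.1}$$

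Order the times, at the cost of a factor $n!$. Put $t_0=0$, $\Delta_j=t_j-t_{j-1}$ and $\xi_j=\sum_{l\ge j}u_l$. Then $|u_j|^\tau\le|\xi_j|^\tau+|\xi_{j+1}|^\tau$ for $j<n$, and $u_n=\xi_n$. So $\prod_j|u_j|^\tau$ is bounded by a sum of at most $2^n$ products $\prod_j|\xi_j|^{\tau m_j}$, with $m_j\in\{0,1,2\}$ and $\sum_jm_j=n$.

By Theorem A, each such product contributes at most $C^n\prod_j\Delta_j^{-H(1+\tau m_j)}$ to the $u$-integral. All these exponents exceed $-1$. Use $\Delta_1\ge t_1-\min J$. Dirichlet's integral then bounds the integral over ordered times by
$$\frac{C^n|J|^{n(1-H(1+\tau))}}{\Gamma\big(1+n(1-H(1+\tau))\big)}.$$
Stirling's formula gives (7.1).

By (7.1), the limit
$$\mathcal L(x,J)=\lim_{N\to\infty}\frac1{2\pi}\int_{-N}^N\int_Je^{iu(Z_t-x)}dt\,du$$
exists in $L^n$ for every even $n$, and
$$\begin{gathered}\|\mathcal L(x,J)\|_n\le C|J|^{1-H}n^H,\\ \|\mathcal L(x,J)-\mathcal L(y,J)\|_n\le C|x-y|^\tau|J|^{1-H(1+\tau)}n^{H(1+\tau)}.\end{gathered}\tag{7.2}$$
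Kolmogorov's criterion gives a jointly continuous version with the stated Hölder regularity. Plancherel's theorem identifies it with the occupation density; see [GH].

Now fix an admissible $\tau>0$ and an even $n\ge2/\tau$. Chain along the grids $(2^{-m}/n)\mathbb Z\cap[-n^q,n^q]$, which have at most $3\cdot2^mn^{q+1}$ points. By (7.2),
$$\Big\|\sup_{|x|\le n^q}\mathcal L(x,[0,1])\Big\|_n\le C(3n^{q+1})^{1/n}\Big(n^H+\sum_{m\ge1}2^{m/n}(2^{-m}/n)^\tau n^{H(1+\tau)}\Big)\le Cn^H.$$
The local time vanishes for $|x|>S_1$, and $\mathbb P(S_1>n^q)\le Ce^{-cn^2}$ by (2.2). Markov's inequality gives $\mathbb P(\mathcal L^*[0,1]>eCn^H)\le e^{-n}+Ce^{-cn^2}$. This is the upper tail bound.

The variable $\mathcal L^*[t,t+r]$ has the law of $r^{1-H}\mathcal L^*[0,1]$. Apply Borel–Cantelli to the intervals $[0,2^{-k}]$, and separately to all dyadic subintervals of $[0,2]$. With monotonicity and subadditivity of $\mathcal L^*$, this gives the two almost sure upper bounds.

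The occupation formula gives $\mathcal L^*(J)\ge|J|/R(J)$. All three lower bounds therefore follow from Theorems B and C. ∎

## 8. Proof of Theorem E

Put $A=\{\sup_{[0,T]}Z\le1\}$. As in [Mol, AM], we relate persistence to the expected maximum. Let $\mu=\mathbb E\sup_{[0,1]}Z\in(0,\infty)$ and
$$\Delta_L=\sup_{[-L,T]}Z-\sup_{[0,T]}Z.$$
Since $Z$ is centered and self-similar with stationary increments,
$$\mathbb E\Delta_L=\mu\big((T+L)^H-T^H\big)\asymp LT^{H-1}\qquad(0<L\le T).\tag{8.1}$$

**Lower bound.** We have $\Delta_L\le\mathbf 1_A+R[-L,0]\,\mathbf 1\{R[-L,0]>1\}$. Take $L=T^{-\delta}$. By (2.2), the expectation of the last term decays faster than any power of $T$. Hence $\mathbb P(A)\ge cT^{H-1-\delta}$ for each $\delta>0$ and all large $T$.

**Upper bound.** We show that, on $A$, it is cheap to make $Z$ exceed $2$ at a small negative time. Fix an integer $m$, and put $N=(\log T)^{2q}$. For $1\le i\le m$ define
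$$J_i=[-N^{2i},-N^{2i-1}],\qquad B_i=\{Z(J_i)\le-\vartheta|J_i|^H\}.$$
By (2.3), $\mathbb P(B_i)\ge\vartheta$. Below, $c$ and $C$ do not depend on $m$, and $T$ is large depending on $m$.

By (2.2), outside an event of probability $o(1/T)$ we have
$$|Z_{-N^{2i-1}}|\le N^{(2i-1)H}(\log T)^q\qquad\text{for all }i\le m.$$
Since $N^H/(\log T)^q\to\infty$, the event $B_i$ then forces $Z_{-N^{2i}}\ge2$. On $A$ this gives $\Delta_{N^{2m}}\ge1$. By (8.1),
$$\mathbb P\Big(A\cap\bigcup_iB_i\Big)\le T^{H-1+o(1)}.\tag{8.2}$$

Put $\mathfrak H_+=\mathfrak H_{[0,\infty)}$, so that $A\in\sigma(\mathfrak H_+)$. Let $\Pi_i$ be the orthogonal projection onto $\mathfrak H_{J_i}$. By Lemma 3(i), $\rho(\mathfrak H_{J_i},\mathfrak H_{J_j})\le CN^{-\alpha/2}$ for $i\ne j$. Schur's test and duality give, for large $T$,
$$\sum_i\|\Pi_ig\|^2\le2\|g\|^2\qquad(g\in\mathfrak H).\tag{8.3}$$

Given $g\in\mathfrak H_+$, consider the functional $h+h'\mapsto\langle g,h\rangle$ on $\mathfrak H_{J_i}+\mathfrak H_+$. By Lemma 3(iii), it is well defined and has norm at most $C\|\Pi_ig\|$. The Riesz representation theorem gives a vector $g_i$ with
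$$g_i\perp\mathfrak H_+,\qquad\Pi_ig_i=\Pi_ig,\qquad\|g_i\|\le C\|\Pi_ig\|.\tag{8.4}$$

Let $(x,\zeta)$ be the Gaussian coordinates in orthonormal bases of $\mathfrak H_+^\perp$ and $\mathfrak H_+$. Represent $B_i$ as a Borel condition on the variables $W(h)$, where $h$ runs through an orthonormal basis of $\mathfrak H_{J_i}$. Define each $W(h)$ as the sum of its two coordinate series. These series converge on sets of full measure that are invariant under $\ell^2$ shifts. On those sets, (8.4) gives
$$\mathbf 1_{B_i}(x,\zeta+g)=\mathbf 1_{B_i}(x+g_i,\zeta).$$

Let $\pi_i(\zeta)$ be the Gaussian measure of the section $\{x:(x,\zeta)\in B_i\}$, and put $G_i=\sqrt{-2\log\pi_i}$. By (2.4) and (8.4),
$$G_i(\zeta+g)\le G_i(\zeta)+C\|\Pi_ig\|.\tag{8.5}$$
Since $\mathbb E\pi_i\ge\vartheta$, we have $\mathbb P(\pi_i\ge\vartheta/2)\ge\vartheta/2$. Then (8.5) and (T3) give $\mathbb EG_i\le C$.

The average $\bar G=m^{-1}\sum_iG_i$ therefore has median at most $C$. By (8.3), (8.5) and the Cauchy–Schwarz inequality,
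$$\bar G(\zeta+g)\le\bar G(\zeta)+Cm^{-1/2}\|g\|.$$
Apply (T3) with $r=\sqrt{2\log T}$. With probability at least $1-1/T$,
$$\min_iG_i\le\bar G\le C+C\sqrt{(\log T)/m},\qquad\text{and so}\qquad\max_i\pi_i\ge cT^{-C/m}.$$
Since $A$ depends only on $\zeta$,
$$\mathbb P\Big(A\cap\bigcup_iB_i\Big)\ge\mathbb E\big[\mathbf 1_A\max_i\pi_i\big]\ge cT^{-C/m}\big(\mathbb P(A)-1/T\big).$$
Together with (8.2), this gives $\mathbb P(A)\le T^{H-1+C/m+o(1)}$. Since $m$ is arbitrary, the theorem follows. ∎
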